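\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{mainquest}{Question}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kM}{\mathcal{M}}
\newcommand{\kN}{\mathcal{N}}
\newcommand{\kS}{\mathcal{S}}
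\newcommand{\kU}{\mathcal{U}}
\newcommand{\kX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Mss}{M^{\mu ss}}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\vol}{vol}

\title[Symplectic compactifications in arbitrary holonomy]{On symplectic compactifications of moduli spaces of hyperholomorphic bundles in arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider polarised manifolds with a hyperk\"ahler metric of arbitrary holonomy, such as abelian varieties of even dimension and products of irreducible symplectic manifolds. We prove that the normalised Donaldson--Uhlenbeck compactification of every irreducible component of the moduli space of stable projectively hyperholomorphic bundles is a symplectic variety. In particular, every such component has Kodaira dimension zero. We also compute the volume of the $L^2$-metric, and identify this metric with the singular Ricci-flat metric of the compactification.
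\end{abstract}
\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section*{Introduction}

Stable bundles on an abelian or $K3$ surface have symplectic moduli spaces, and these can be completed to projective symplectic varieties. The purpose of this paper is to prove the corresponding statement in higher dimension. Let $(X,h)$ be a polarised manifold of dimension $2n\geq 4$ with a hyperk\"ahler metric of K\"ahler class $h$. We make no assumption on the holonomy: the metric may be flat, or a product. We show that each irreducible component $M$ of the moduli space of stable projectively hyperholomorphic bundles on $X$ has a natural projective compactification $\Mbar$ with symplectic singularities (see Theorem~\ref{thm_intro}).

The symplectic form on moduli spaces of sheaves on surfaces was found by Mukai \cite{Muk84}. For abelian surfaces, Yoshioka \cite{Yos01} described the smooth projective moduli spaces through their Albanese fibration. Verbitsky \cite{Ver96} identified the bundles for which Mukai's theorem persists on an arbitrary compact hyperk\"ahler manifold. A slope stable bundle $E$ of rank $r$ is \emph{projectively hyperholomorphic} if the class
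\[
\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2
\]
is fixed by the action of $SU(2)$ on cohomology. In this case $\PP(E)$ extends to the twistor family of $X$, and the $L^2$-metric on the moduli space is hyperk\"ahler.

These moduli spaces are usually not compact. Verbitsky \cite{Ver99} proposed to use them to produce compact hyperk\"ahler manifolds, and studied their compactness under additional assumptions on $X$ and on the Chern classes. The difficulty lies at the boundary. On a surface, Mukai's form is non-degenerate at every simple sheaf, by Serre duality. In higher dimension, non-degeneracy is a hard Lefschetz theorem for the cohomology of $\cEnd(E)$, and its proof needs a smooth Hermite--Einstein connection. A priori the form could therefore degenerate along a large divisor of singular or strictly semistable sheaves, and the moduli space could be of general type.

Earlier work falls into two groups. On irreducible holomorphic symplectic manifolds, Markman \cite{Mar24a} constructed non-rigid examples, and Bottini \cite{Bot24} and O'Grady \cite{OG26b} identified particular moduli spaces with manifolds of type OG10 and $K3^{[a^2+1]}$. We refer to \cite{OG26a} for a survey. On arbitrary polarised manifolds, Greb and Toma \cite{GT17} constructed a projective moduli space $\Mss$ of slope semistable sheaves, which generalises the Donaldson--Uhlenbeck space of a surface. It was compared with the gauge-theoretic compactification by Greb, Sibley, Toma and Wentworth \cite{GSTW21}. The extension of the $L^2$-form as a positive current was studied by Biswas and Schumacher \cite{BS16}. These general results do not determine the canonical class.

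Recall that a normal variety is \emph{symplectic} if its smooth locus carries a holomorphic symplectic form which extends to a holomorphic form on a resolution \cite{Bea00}. Our main result is the following.

\begin{mainthm}[Theorem~\ref{thm_main}]\label{thm_intro}
Let $(X,h)$ be a polarised manifold of dimension $2n\geq 4$, endowed with a hyperk\"ahler structure of K\"ahler class $h$. Let $M$ be an irreducible component, with its reduced structure, of the moduli space of $\mu_h$-stable projectively hyperholomorphic bundles with fixed determinant. Let $\Mbar$ be the normalisation of the closure of $M$ in $\Mss$. Then
\begin{itemize}
\item $\Mbar$ is a projective symplectic variety;
\item the K\"ahler form $\Omega_h$ of the $L^2$-metric satisfies
\[
\int_{M_{\rm reg}}\Omega_h^{\dim M}=\int_{\Mbar}N^{\dim M},
\]
where $N$ is the ample determinant class on $\Mss$, normalised as in Theorem~\ref{thm_GT}.
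\end{itemize}
\end{mainthm}

There is no coprimality or genericity assumption, and the moduli scheme may be everywhere non-reduced along $M$. The theorem also allows the connections to bubble along moving families of subvarieties of codimension two, as they do on products and on abelian varieties (see Section~\ref{sec_examples}).

\subsection*{Idea of proof}
We deform the bundles along a twistor line, and show that a compactification of $M$ deforms with them over a small disc. The classes of the holomorphic $2$-forms on the fibres trace out a conic. This forces the canonical class of a nearby fibre to have degree zero, and its volume to be at most the $L^2$-volume of $M$. The central fibre could have further components, which would prevent us from drawing any conclusion about $M$. To control them we prove, by restricting Uhlenbeck limits to curves, that the $L^2$-volume is at most the degree of $\Mbar$. Hence the other components have volume zero. A numerical argument with exceptional curves then shows that the symplectic form does not degenerate along any divisor of $\Mbar$.

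\subsection*{Corollaries and open questions}
The two parts of Theorem~\ref{thm_intro} have consequences for the birational geometry of $M$ and for its metric.

\begin{maincor}[Corollaries~\ref{cor_kodaira} and \ref{cor_metric}]
In the setting of Theorem~\ref{thm_intro}, the variety $M$ has Kodaira dimension zero. Its $L^2$-metric is the singular Ricci-flat K\"ahler metric of $\Mbar$ in the class $N$.
\end{maincor}

For abelian varieties we obtain an analogue of Yoshioka's description. Write $\Sigma(E)\subset X$ for the group of translations preserving the isomorphism class of the projective bundle $\PP(E)$.

\begin{maincor}[Corollary~\ref{cor_abelian}]
Suppose that $X$ is an abelian variety. Then $\Mbar$ has a finite \'etale cover $B\times Z$, where $B$ is an abelian variety and $Z$ is a projective symplectic variety with $H^1(Z,\kO_Z)=0$. Moreover, $\dim B\geq\dim X-\dim\Sigma(E)$ for every $E\in M$.
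\end{maincor}

For a primitive Mukai vector on an abelian surface, the role of $Z$ is played by a contraction of a manifold of generalised Kummer type. Our method does not identify $Z$ in higher dimension.

\begin{mainquest}
Which symplectic varieties $Z$ arise from simple abelian varieties of dimension at least four?
\end{mainquest}

The rationality of the K\"ahler class is used twice, for the projectivity of Gieseker moduli spaces and for the restriction to curves. We do not treat arbitrary K\"ahler classes.

\subsection*{Structure of the paper}
Section~\ref{sec_prelim} recalls Verbitsky's theorem and the space $\Mss$. In Section~\ref{sec_volume} we bound the volume of the $L^2$-metric. Section~\ref{sec_family} contains the construction of the family over a twistor disc. We prove Theorem~\ref{thm_intro} and its corollaries in Section~\ref{sec_main}, and give examples in Section~\ref{sec_examples}. Two lemmas on families over a disc are proved in the appendices.

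\subsection*{Notation}
We write $D$ for a disc centred at $0$, which we shrink whenever necessary, and $Y_t$ for the fibre of a space $Y\to D$. The symbol $\int_X$ also denotes integration along the fibres of a projection $X\times S\to S$. Chern classes are taken in singular cohomology. We normalise $dd^c$ so that a Hermitian line bundle with local frame $s$ has Chern form $-dd^c\log\|s\|^2$.

\section{Hyperholomorphic bundles and their moduli spaces}\label{sec_prelim}

In this section we fix the setting and state the results on which the proof relies. Throughout the paper, $X$ is a connected projective manifold of dimension $2n\geq4$ with a hyperk\"ahler structure $(I,J,K)$, where $I$ is the given complex structure and $h=[\omega_I]$ is the class of an ample line bundle.

\subsection{The twistor family}
Let $P$ be the real vector space spanned by the K\"ahler forms $\omega_I,\omega_J,\omega_K$, and let $q$ be the quadratic form for which this basis is orthonormal. We identify elements of $P_\CC$ with their cohomology classes. For $x\in P_\CC$ we put $x^\sharp=(2n-1)!\,{*x}$, where $*$ is the complex linear Hodge operator. Thus $h^\sharp=\omega_I^{2n-1}$.

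Let $\kX\to D$ be the twistor family over a disc centred at $I$, with fibres $X_t$. As a smooth manifold it is $X\times D$, and the sections $\{x\}\times D$ are holomorphic. Put $\sigma=\omega_J+i\omega_K$. In a suitable coordinate, the holomorphic symplectic form of $X_t$ is
\[
\sigma_t=\sigma+2t\omega_I-t^2\bar\sigma .
\]
These vectors parametrise an open subset of the smooth conic $\{q=0\}\subset\PP(P_\CC)$. The form $\sigma_t^\sharp$ has type $(2n,2n-2)$ on $X_t$.

Fix an integer $r\geq2$ and a line bundle $\Lambda$ on $X$, with a Hermite--Einstein metric. The local $r$-th roots of $\Lambda$ define a $\mu_r$-gerbe $\alpha$ on the underlying smooth manifold, hence on $\kX$. By a \emph{twisted sheaf} we mean an $\alpha$-twisted coherent sheaf. In rank $r$, its determinant is an ordinary line bundle. On $X_0=X$ we identify twisted and ordinary sheaves through $F\mapsto F\otimes\Lambda^{-1/r}$.

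For a flat family $\kF$ of twisted sheaves, parametrised by a complex space $S\to D$, the perfect complex $R\mathcal{H}om(\kF,\kF)$ is untwisted. We set
\begin{equation}\label{eq_Theta}
\Delta(\kF)=-\ch_2R\mathcal{H}om(\kF,\kF),\qquad
\Theta(x)=\int_X\Delta(\kF)\,x^\sharp\in H^2(S,\CC),\quad x\in P_\CC .
\end{equation}
This agrees with the usual discriminant, and it makes sense if $\kF$ is twisted by a Brauer class on $S$ as well.

\subsection{Verbitsky's theorem}
\begin{df}
A $\mu_h$-stable bundle $E$ on $X$ is \emph{projectively hyperholomorphic} if $\Delta(E)$ is $SU(2)$-invariant.
\end{df}

Assume that there is such a bundle $E$, of rank $r$ and determinant $\Lambda$. The trace-free curvature of its Hermite--Einstein connection is $SU(2)$-invariant \cite[Theorem~2.5 and Section~11]{Ver96}. Therefore $E\otimes\Lambda^{-1/r}$ extends to a twisted holomorphic bundle on $\kX$. Let $p\colon\PP\to\kX$ be the associated projective bundle. As in \cite{Yos06}, the functor $F\mapsto p^*F\otimes\kO_\PP(1)$ identifies twisted sheaves with a class of ordinary sheaves on $\PP$ which is open in flat families, and it preserves Ext groups.

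Applying \cite[Section~6]{KO89} to $\PP\to D$, we obtain a relative moduli space $\kS\to D$ of simple twisted sheaves. It is a locally Hausdorff complex space with local universal families. Two points of a fibre can be separated in $\kS$ unless there is a non-zero homomorphism between the corresponding sheaves. Let $\kS^s\subset\kS$ be the reduced locally closed subspace of slope stable twisted bundles of rank $r$, with trivial determinant and $SU(2)$-invariant discriminant. Stability on $X_t$ always refers to the hyperk\"ahler metric.

\begin{thm}[{Verbitsky \cite[Sections~6 and 11]{Ver96}, see also \cite{KV98}}]\label{thm_Ver}
\leavevmode
\begin{enumerate}
\item Keeping the Hermite--Einstein connection fixed and changing the complex structure defines a real analytic isomorphism $\kS^s\simeq\kS^s_0\times D$ over $D$, which we call \emph{twistor transport}.
\item The $L^2$-metric on the smooth locus of $\kS^s_0$ is hyperk\"ahler. Its K\"ahler forms extend to a linear family of $2$-forms $\Omega_x$, $x\in P_\CC$, which we normalise as follows. Let $\kE$ be a holomorphic family in the smooth locus of $\kS^s_t$, with a fibrewise Hermite--Einstein metric $H$. Then $\Omega_x$ pulls back to $\int_X\Delta(\kE,H)\wedge x^\sharp$.
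\end{enumerate}
\end{thm}

\begin{rmk}
The twist does not affect the proof, which only involves the connection on $\cEnd(E)$. Stable twisted bundles have Hermite--Einstein connections by \cite{Per21}. The implicit function theorem shows that these depend real analytically on the bundle and on $t$, and that stability is an open condition.
\end{rmk}

From now on, $M$ is an irreducible component of $\kS^s_0$, of dimension $d=2g$. We assume $g\geq1$, since Theorem~\ref{thm_intro} is trivial for a point. On the hyperk\"ahler manifold $M_{\rm reg}$ we have the pointwise identity
\begin{equation}\label{eq_pointwise}
\Omega_x^d=q(x)^g\,\Omega_h^d .
\end{equation}
We put $\vol(M)=\int_{M_{\rm reg}}\Omega_h^d$.

\begin{rmk}\label{rmk_anymetric}
For a family of bundles on $X_t$, the fibre integral which computes $\Omega_{\sigma_t}$ can be formed with $-\ch_2$ of any Hermitian metric on $\cEnd(\kE)$. Indeed, two such Chern forms differ by $dd^c\beta$ with $\beta$ of type $(1,1)$, and $\int_X\beta\wedge\sigma_t^\sharp=0$ for reasons of type.
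\end{rmk}

\subsection{The Donaldson--Uhlenbeck compactification}
\begin{thm}[{\cite[Main Theorem and Section~5]{GT17}}]\label{thm_GT}
Fix a numerical class of positive rank on $X$ and a determinant. There are a reduced projective scheme $\Mss$ and an ample rational class $N$ on it with the following properties.
\begin{enumerate}
\item Every flat family of $\mu_h$-semistable sheaves with these invariants, over a weakly normal base $S$, induces a morphism $\psi\colon S\to\Mss$ such that $\psi^*N=\Theta(h)$.
\item Two $\mu_h$-stable sheaves with non-isomorphic double duals have different images.
\end{enumerate}
\end{thm}

In \cite{GT17} the ample class is described by a determinant line bundle. By Grothendieck--Riemann--Roch, its first Chern class is $\frac12\Theta(h)$. We let $\Mbar$ be the normalisation of the closure of the image of $M$ in $\Mss$. It is birational to $M$, and we still write $N$ for the ample class on it.

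The next construction lets us avoid strictly Gieseker semistable sheaves.

\begin{construction}\label{constr}
Choose $k\geq1$ such that $\chi(E)-k$ is coprime to $r$ for $E\in M$, and fix distinct points $x_1,\dots,x_k\in X$. For a simple twisted bundle $E$ on $X_t$, let
\[
Q_E\simeq(\PP^{r-1})^k\subset\kS_t,\qquad f:=\dim Q_E=k(r-1),
\]
be the variety of kernels of surjections $E\to\bigoplus_i\kO_{x_i}$. This family differs from a constant one only in codimension $2n\geq4$, so $\Theta$ vanishes on $Q_E$.

For $E\in M$ these kernels are $\mu_h$-stable. Let $G$ be the Gieseker moduli space of sheaves with their Hilbert polynomial. By the choice of $k$, it consists of stable sheaves, so it is a projective open subset of $\kS_0$. It carries a universal family $\kF$ \cite[Section~4.6]{HL10}.
\end{construction}

Theorem~\ref{thm_GT} also applies to the invariants of these kernels. We denote the resulting space by $R$, and its ample class again by $N$.

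\begin{lem}\label{lem_sameM}
The rational map $M\dashrightarrow R$ sending $E$ to the image of $Q_E$ extends to a finite morphism $\Mbar\to R$. This morphism is birational onto its image and preserves the class $N$.
\end{lem}
\begin{proof}
The image of $Q_E$ is a point since $\Theta(h)$ vanishes on it, and this point determines $E$ by Theorem~\ref{thm_GT}(2). Let $T$ be a smooth projective curve with a rational map to $M$. By Langton's theorem \cite[Theorem~2.B.1]{HL10}, after a finite cover it carries a flat family $\kE$ of $\mu_h$-semistable sheaves extending the given bundles. At each $x_i$, choose a line bundle quotient of $\kE|_{\{x_i\}\times T}$. The kernel of the resulting surjection is a flat family of $\mu_h$-semistable sheaves with the same class $\Theta(h)$.

It follows that, on a resolution of the graph of $\Mbar\dashrightarrow R$, the two pull-backs of $N$ have the same degree on all curves meeting a dense open subset. Hence they are numerically equivalent. Both are pull-backs of ample classes, so the two projections contract the same curves. The statement follows.
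\end{proof}

\section{The volume of the $L^2$-metric}\label{sec_volume}

The aim of this section is to extend $\Omega_h$ to a positive current in the class $N$, with no correction by boundary divisors. We compare the Donaldson functional on $X$ with the one on a curve, a technique which goes back to Donaldson \cite{Don87}.

\begin{prop}\label{prop_volume}
Let $\widetilde M\to\Mbar$ be a projective resolution.
\begin{enumerate}
\item The form $\Omega_\sigma$ extends to a holomorphic $2$-form on $\widetilde M$.
\item There is a closed positive current on $\widetilde M$ in the class $N$ which agrees with $\Omega_h$ on a dense Zariski open subset. In particular, $\vol(M)\leq\int_{\Mbar}N^d$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a multisection of $\bigcup_{E\in M}Q_E\to M$ and resolve its closure in $G$. We obtain a smooth projective variety $W$ with a generically finite morphism onto $\widetilde M$ and a flat family $\kF$ on $X\times W$. Put $\kE=\kF^{\vee\vee}$. Over a dense Zariski open subset $W^\circ$, this is a family of bundles in $M_{\rm reg}$.

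The locus where $\kF$ is not locally free has codimension at least two in every fibre $X\times\{s\}$, and it is finite in a general one. It therefore has codimension at least three in $X\times W$, and $\Delta(\kE)=\Delta(\kF)$. Let $U\subset X\times W$ be the open set where $\kE$ is locally free. A finite locally free resolution of $\kE$, with Hermitian metrics, gives a smooth closed $(2,2)$-form $\gamma$ on $X\times W$ representing $\Delta(\kE)$.

The determinant of $\kE$ is the external product of $\Lambda$ with a line bundle on $W$, and we fix a product metric on it. Choose a smooth metric $H'$ on $\kE|_U$ which induces this metric. Let $H$ be the fibrewise Hermite--Einstein metric over $W^\circ$ with the same determinant. Bott--Chern theory provides smooth $(1,1)$-forms $\beta$ on $U$ and $\widetilde\Delta(H,H')$ on $X\times W^\circ$ such that
\[
\Delta(\kE,H')=\gamma+dd^c\beta,\qquad \Delta(\kE,H)=\Delta(\kE,H')+dd^c\widetilde\Delta(H,H').
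\]
As in Remark~\ref{rmk_anymetric}, the closed $(2,0)$-form $\int_X\gamma\wedge\sigma^\sharp$ on $W$ extends the pull-back of $\Omega_\sigma$. Taking the trace along $W\to\widetilde M$ proves (1).

The smooth form $\gamma_h=\int_X\gamma\wedge\omega_I^{2n-1}$ represents $N$, by Theorem~\ref{thm_GT} and Lemma~\ref{lem_sameM}. On $W^\circ$ we have
\[
\Omega_h=\gamma_h+dd^c\varphi,\qquad \varphi=\int_X\bigl(\beta+\widetilde\Delta(H,H')\bigr)\wedge\omega_I^{2n-1}.
\]
We claim that $\varphi$ is bounded above. It suffices to show that every sequence $s_j\in W^\circ$ has a subsequence on which $\varphi$ is bounded above.

We may assume that $s_j\to s_\infty\in W$. By Uhlenbeck compactness \cite{Tia00,BS94} (see also \cite{GSTW21}), we may also assume that the connections of $(\kE_{s_j},H_{s_j})$ converge smoothly, up to unitary gauge transformations, on compact subsets of the complement of an analytic set $Z$ of codimension at least two. The limit extends to a $\mu_h$-polystable reflexive sheaf $E_\infty$. By the Mehta--Ramanathan theorem \cite[Theorem~7.2.1]{HL10}, there is a smooth complete intersection curve $C\subset X$ such that
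\[
C\cap Z=\emptyset,\qquad C\times\{s_\infty\}\subset U,\qquad E_\infty|_C\text{ is semistable}.
\]
Write $a\,\omega_I^{2n-1}=\delta_C+dd^c\xi$, where $a>0$ and $\xi$ is a Green form, integrable on $X$ and smooth away from $C$. For $s\in W^\circ$ we get
\begin{equation}\label{eq_green}
a\,\varphi(s)=\int_C\beta_s+\int_C\widetilde\Delta(H_s,H'_s)+\int_X\xi\wedge\bigl(\Delta(\kE_s,H_s)-\gamma_s\bigr).
\end{equation}

The first term is bounded near $s_\infty$. The third is bounded along our sequence. Indeed, the forms $\Delta(\kE_{s_j},H_{s_j})$ are uniformly bounded near $C$, and they are bounded in $L^1(X)$ because the Yang--Mills energy of a Hermite--Einstein connection is a topological constant.

It remains to bound the second term from above. By \cite[Theorem~I.2]{Fal93}, there is a non-zero bundle $B$ on $C$ with $H^*(C,E_\infty\otimes B)=0$. Fix metrics on $B$ and on $C$. For a Hermitian holomorphic bundle $(V,H_V)$ on $C$ with $\chi(V\otimes B)=0$, let $\tau(V,H_V)\geq0$ be the squared Quillen norm of the canonical section of $\det R\Gamma(C,V\otimes B)^{-1}$. By \cite{Qui85}, this is a continuous function of the unitary connection, invariant under unitary gauge transformations, and it is positive exactly when $V\otimes B$ has no cohomology.

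Consequently, $\tau(\kE_{s_j}|_C,H_{s_j})$ tends to a positive limit, while $\tau(\kE_{s_j}|_C,H'_{s_j})$ stays bounded. Since $H$ and $H'$ have the same determinant, the anomaly formula \cite{BGS88} reads
\[
\frac{\rk B}{2r}\int_C\widetilde\Delta(H_{s_j},H'_{s_j})=\log\tau(\kE_{s_j}|_C,H'_{s_j})-\log\tau(\kE_{s_j}|_C,H_{s_j})
\]
for large $j$. The right-hand side is bounded above, and the claim follows from \eqref{eq_green}.

Since $\Omega_h\geq0$, the function $\varphi$ extends to a $\gamma_h$-plurisubharmonic function on $W$. Pushing $\gamma_h+dd^c\varphi$ forward to $\widetilde M$ and dividing by the degree, we obtain the required current. Finally, the non-pluripolar Monge--Amp\`ere mass of a positive current in a nef and big class is at most the top self-intersection of that class \cite[Section~1]{BEGZ10}. This gives the inequality.
\end{proof}

\section{A proper family over a twistor disc}\label{sec_family}

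The manifolds $X_t$ need not be projective, so we cannot use Gieseker moduli spaces on them. We use instead the fact that compactness spreads from one fibre to its neighbours (Lemma~\ref{lem_proper}). The result is the following.

\begin{prop}\label{prop_family}
After shrinking $D$, there is a proper holomorphic map $\kM\to D$ from a complex manifold, smooth with connected fibres of dimension $d$ over $D\setminus\{0\}$, whose central fibre $\sum_im_iM_i$ has simple normal crossings and projective components. Moreover, there are a continuous map $\psi\colon\kM_0\to R$, algebraic on each $M_i$, and a linear map $\theta\colon P_\CC\to H^2(\kM,\CC)$, defined over $\mathbb{R}$, such that:
\begin{enumerate}
\item $\theta(h)|_{\kM_0}=\psi^*N$, and one of the components, denoted by $M_0$, has the same image in $R$ as $\Mbar$;
\item for $t\neq0$, the class $\theta(\sigma_t)|_{\kM_t}$ is represented by a closed holomorphic $2$-form $\tau_t$;
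\item for $t\neq0$, we have $\displaystyle 0<\int_{\kM_t}(\Real\tau_t)^d\leq q(\Real\sigma_t)^g\vol(M)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: a proper family of sheaves.}
There is no non-zero homomorphism between two distinct members of $G$. By Lemma~\ref{lem_proper}, the subset $G\subset\kS_0$ has a Hausdorff neighbourhood in $\kS$ which is proper over $D$. Let $\kN$ be the reduced closed subspace of this neighbourhood formed by the twisted sheaves which have trivial determinant and are not locally free at any $x_i$. Then $\kN\to D$ is proper and $\kN_0$ is projective.

Fix a smooth point $E_0\in M$ which lies on no other component of $\kS^s_0$. By Theorem~\ref{thm_Ver}, it has a neighbourhood $\kK$ in $\kS^s$ which twistor transport identifies with the product of a ball in $M$ and $D$. In particular, $\kK$ is irreducible of dimension $d+1$, with irreducible fibres over $D$.

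We claim that a neighbourhood of $Q_{E_0}$ in $\kN$ is the $(\PP^{r-1})^k$-bundle $\bigcup_{E\in\kK}Q_E\to\kK$, if $\kK$ is small enough. Near $x_i$, a member $F$ of $Q_{E_0}$ is isomorphic to $\kO^{r-1}\oplus\mathfrak m_{x_i}$. Since $\dim X\geq3$, we have $\mathcal{E}xt^1(\mathfrak m_{x_i},\kO)=0$, and hence $\mathcal{E}xt^1(F,F)_{x_i}=T_{x_i}X$. So moving the point gives a versal deformation of this germ. It follows that any small deformation of $F$ is the kernel of a surjection from a deformation of $E_0$ onto the structure sheaves of $k$ sections. In $\kN$ these sections are the $\{x_i\}\times D$, which proves the claim.

\smallskip
\emph{Step 2: construction of $\kM$.}
The relative Douady space of $\kN\to D$ is a Hausdorff complex space \cite{Pou69}. Its central fibre is the Hilbert scheme of $\kN_0$, whose connected components are projective. We apply Lemma~\ref{lem_proper} to the connected component containing $[Q_{E_0}]$, and obtain an open subset of the Douady space which is proper over $D$.

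By Step 1, the subspaces close to $Q_{E_0}$ are exactly the fibres $Q_E$ with $E\in\kK$. Hence $\kK$ is identified with an open subset of an irreducible component $\kH$, which is proper over $D$. Let $\kM\to\kH$ be a resolution by blow-ups such that $\kM_0$ has simple normal crossings. Its components are projective.

After shrinking $D$, the fibres $\kM_t$ with $t\neq0$ are smooth and bimeromorphic to $\kH_t$. They are connected: monodromy permutes their components transitively and preserves the one determined by $\kK_t$. The closure of $\{[Q_E]:E\in M\}$ is an irreducible component of $\kH_0$, and we let $M_0$ be a component of $\kM_0$ which dominates it.

\smallskip
\emph{Step 3: the maps $\psi$ and $\theta$.}
Pull the universal subspace back to $\kM$ and resolve its singularities. We obtain a manifold $\kU$ with proper maps
\[
\kM\xleftarrow{\ \pi\ }\kU\xrightarrow{\ e\ }\kN ,
\]
and the general fibre of $\pi$ is $(\PP^{r-1})^k$. Shrink $D$ so that $\kU$ is smooth over $D\setminus\{0\}$, and so that $\kU$ and $\kM$ retract onto their central fibres. Since $(\PP^{r-1})^k$ is Fano, a multiple $\eta$ of $c_1(\kU)^f$ satisfies $\pi_*\eta=1$. We define
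\[
\theta(x)=\pi_*\bigl(\eta\cdot e^*\Theta(x)\bigr),
\]
where $\Theta$ is associated with the twisted universal family on $\kN$, as in \eqref{eq_Theta}.

Applying Theorem~\ref{thm_GT} to the weak normalisation of $\kN_0$, we get a continuous map $\psi'\colon\kN_0\to R$ with $\psi'^*N=\Theta(h)$. Let $A$ be an ample class on $\kN_0$ and let $[Z]\in\kH_0$. As a flat limit of connected manifolds, $Z$ is connected and of pure dimension $f$. Moreover,
\[
\int_Z\Theta(h)A^{f-1}=\int_{Q_{E_0}}\Theta(h)A^{f-1}=0 .
\]
So $\psi'$ is constant on $Z$, and $\psi'\circ e=\psi\circ\pi$ on $\kU_0$ for a unique map $\psi\colon\kM_0\to R$. This map is continuous and has an algebraic graph, so it is a morphism on each $M_i$.

Let $\widehat N\in H^2(\kM)$ be the class which restricts to $\psi^*N$. Then $e^*\Theta(h)=\pi^*\widehat N$, because this holds on $\kU_0$. The projection formula gives $\theta(h)=\widehat N$, and (1) follows.

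\smallskip
\emph{Step 4: the form $\tau_t$.}
Fix $t\neq0$, and let $\kF$ be the pull-back of the universal family to $X_t\times\kU_t$. It is torsion-free, being flat over $\kU_t$ with torsion-free general fibre. There is a dense Zariski open subset $V\subset\kM_t$ which embeds in $\kH_t$, and over which the following conditions hold:
\begin{itemize}
\item the universal subspace is smooth;
\item $\kF^{\vee\vee}$ is a family of simple twisted bundles;
\item $\kF^{\vee\vee}/\kF$ is invertible on the union of the $\{x_i\}\times\pi^{-1}(V)$.
\end{itemize}
Indeed, these conditions fail on analytic subsets, and they hold over $\kK_t$.

The classifying map $\pi^{-1}(V)\to\kS_t$ of $\kF^{\vee\vee}$ is constant along the fibres of $\pi$ over $\kK_t$. Its differential along the fibres therefore vanishes identically, and it descends to a holomorphic map $z\mapsto E_z$ on $V$. The subspace parametrised by $z$ is contained in $Q_{E_z}$ and has the same dimension, so it equals $Q_{E_z}$. In particular, $z\mapsto E_z$ is injective.

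Choose a modification of $X_t\times\kU_t$, which is an isomorphism over $V$, on which $\cEnd(\kF)^{\vee\vee}$ becomes locally free modulo torsion. Give this bundle a metric and push its form $-\ch_2$ forward. We get a closed $(2,2)$-current which represents $\Delta(\kF)$ outside an analytic subset of codimension at least two. Over $V$, this subset can be taken to have codimension $2n$. After adding a combination of its components of codimension two, we obtain a closed $(2,2)$-current $T$ which represents $\Delta(\kF)$ and is a Chern form over $V$.

Represent $\eta|_{\kU_t}$ by a closed $(f,f)$-form, and put
\[
\tau_t=\pi_*\Bigl(\eta\wedge\int_XT\wedge\sigma_t^\sharp\Bigr).
\]
This is a closed current of type $(2,0)$, hence a holomorphic form, and it represents $\theta(\sigma_t)$. This proves (2). Note that we have not assumed $\kM_t$ to be K\"ahler.

\smallskip
\emph{Step 5: the volume of $\tau_t$.}
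Let $V^s\subset V$ be the non-empty open set where $E_z$ is stable. We show that it is connected and has full measure, by an argument in the spirit of \cite{Tel08}. The bundle $E_z$ fails to be stable exactly when there is a non-zero, pointwise decomposable map $L\to\bigwedge^sE_z$, where $0<s<r$ and $L$ is an $\alpha^s$-twisted line bundle of non-negative degree. Such line bundles form countably many torsors under the compact torus $\Pic^0(X_t)$. For each torsor, the maps in question, taken up to scalars, form a complex space which is proper over $V$. Hence $V\setminus V^s$ is a countable union of closed analytic subsets, each different from $V$. This gives the assertion.

Twistor transport defines an injective real analytic map $j\colon V^s\to\kS^s_0$. It sends a non-empty open subset, lying over $\kK_t$, diffeomorphically onto an open subset of $M_{\rm reg}$. By analytic continuation, $j(V^s)\subset M$, and the preimage of the singular locus of $\kS^s_0$ has measure zero. Outside this preimage we have $\tau_t=j^*\Omega_{\sigma_t}$, by Theorem~\ref{thm_Ver}(2) and Remark~\ref{rmk_anymetric}. By \eqref{eq_pointwise},
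\[
(\Real\tau_t)^d=q(\Real\sigma_t)^g\,j^*\Omega_h^d
\]
almost everywhere on $\kM_t$. The left-hand side is a positive multiple of $\tau_t^g\wedge\bar\tau_t^g$, so it is non-negative, and it is not identically zero. Since $j$ is injective, (3) follows.
\end{proof}

\section{Symplectic compactifications}\label{sec_main}

We now combine the two preceding sections.

\begin{thm}\label{thm_main}
Let $M$ be an irreducible component of the moduli space of $\mu_h$-stable projectively hyperholomorphic bundles with fixed determinant on $X$, and let $d=\dim M$. Then $\Mbar$ is a projective symplectic variety, and $\vol(M)=\int_{\Mbar}N^d$.
\end{thm}
\begin{proof}
Let $\kM\to D$ be the family of Proposition~\ref{prop_family}. Consider the homogeneous polynomials
\[
u(x)=\int_{\kM_t}\theta(x)^{2g},\qquad w(x)=\int_{\kM_t}c_1(K_{\kM})\,\theta(x)^{2g-1}
\]
on $P_\CC$. They do not depend on $t\neq0$, and they can also be computed on the cycle $\sum_im_iM_i$.

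We determine them by the argument which Bogomolov \cite{Bog96} used for the Fujiki relation. On $\kM_t$ we have $\tau_t^{g+1}=0$. The product of $\tau_t^g$ with a Chern form of $K_{\kM}$ also vanishes, since it has type $(d+1,1)$. Expanding $u(\sigma_t+y)$ and $w(\sigma_t+y)$ in powers of $y$, we see that both polynomials vanish to order at least $g$ at $\sigma_t$. This holds for all $t\neq0$, so both are divisible by $q^g$. Comparing degrees, we conclude that
\begin{equation}\label{eq_polys}
u=c\,q^g\quad\text{for a constant }c,\qquad w=0 .
\end{equation}

Evaluating $u$ at $\Real\sigma_t$ and using Proposition~\ref{prop_family}(3), we find $c\leq\vol(M)$. Evaluating it at $h$ and using Proposition~\ref{prop_volume}, we obtain
\[
\sum_im_i\int_{M_i}\psi^*N^d=c\leq\vol(M)\leq\int_{\Mbar}N^d\leq\int_{M_0}\psi^*N^d .
\]
The last inequality holds because $\psi|_{M_0}$ lifts to a generically finite morphism $M_0\to\Mbar$, by Lemma~\ref{lem_sameM}. All the terms of the sum are non-negative, so equality holds throughout. This proves the formula for the volume. It also shows that $M_0\to\Mbar$ is birational, and that $\dim\psi(M_i)<d$ for $i\neq0$.

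We can now apply Lemma~\ref{lem_degree}. Its second hypothesis holds because $\tau_t^g\neq0$, and its third one is the equality $w(h)=0$ from \eqref{eq_polys}. We get
\[
K_{M_0}\cdot N^{d-1}\leq0 .
\]
By Proposition~\ref{prop_volume}(1), the form $\Omega_\sigma$ is holomorphic on the resolution $M_0$. So $K_{M_0}$ is represented by the effective divisor of zeros of $\Omega_\sigma^g$. Since $N$ is ample on $\Mbar$, every component of this divisor is exceptional over $\Mbar$. Thus $\Omega_\sigma$ defines a holomorphic form on $\Mbar_{\rm reg}$ which is non-degenerate in codimension one, hence everywhere. As it extends to $M_0$, the variety $\Mbar$ is symplectic.
\end{proof}

\subsection{Corollaries of the main result}

\begin{cor}\label{cor_kodaira}
In the setting of Theorem~\ref{thm_main}, every smooth projective model of $M$ has Kodaira dimension zero.
\end{cor}
\begin{proof}
A symplectic variety has canonical singularities and trivial canonical bundle \cite{Bea00}.
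\end{proof}

By \cite{EGZ09}, the class $N$ on $\Mbar$ contains a unique singular Ricci-flat K\"ahler metric. It has bounded local potentials, and it is smooth on $\Mbar_{\rm reg}$.

\begin{cor}\label{cor_metric}
In the setting of Theorem~\ref{thm_main}, this metric agrees with $\Omega_h$ on $M_{\rm reg}$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm_main}, the current of Proposition~\ref{prop_volume}(2) has full Monge--Amp\`ere mass. By \eqref{eq_pointwise}, its Monge--Amp\`ere measure is a constant multiple of $\Omega_\sigma^g\wedge\overline{\Omega}{}_\sigma^g$. The pull-back of the singular Ricci-flat metric has the same class and the same measure. The two currents coincide by the uniqueness in \cite[Theorem~A]{BEGZ10}.
\end{proof}

\begin{cor}\label{cor_abelian}
In the setting of Theorem~\ref{thm_main}, suppose that $X$ is an abelian variety. Then $\Mbar$ has a finite \'etale cover $B\times Z$, where $B$ is an abelian variety and $Z$ is a projective symplectic variety with $H^1(Z,\kO_Z)=0$. For every $E\in M$ we have $\dim B\geq\dim X-\dim\Sigma(E)$.
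\end{cor}
\begin{proof}
By \cite[Theorem~8.3]{Kaw85}, the Albanese map of a projective variety with canonical singularities and trivial canonical bundle becomes a product after an isogeny. Iterating, we find a cover $B\times Z$ with $H^1(Z,\kO_Z)=0$. A resolution of $Z$ has no non-zero holomorphic $1$-forms. Hence the symplectic form is a sum of forms on the two factors, and $Z$ is symplectic.

Let $A$ be the identity component of the group
\[
\{(a,L)\in X\times\Pic^0(X)\ :\ t_a^*\Lambda\otimes L^r\simeq\Lambda\}.
\]
It is isogenous to $X$, and it acts on $M_{\rm reg}$ by $E\mapsto t_a^*E\otimes L$. The kernel of this action has dimension at most $\dim\Sigma(E)$. By the Nishi--Matsumura theorem \cite{Mat63}, an abelian variety which acts faithfully on a smooth variety maps to its Albanese variety with finite kernel. The Albanese variety of $M_{\rm reg}$ has dimension at most $\dim B$, which gives the inequality.
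\end{proof}

\section{Examples}\label{sec_examples}

In this section we describe some bundles on manifolds of reducible holonomy to which Theorem~\ref{thm_main} applies. Every stable bundle on a $K3$ or abelian surface is projectively hyperholomorphic. Invariance of the trace-free curvature is preserved by tensor products, and by pull-back along maps which are holomorphic for $I$, $J$ and $K$.

\begin{example}[Products of surfaces]
Let $X=S_1\times S_2$ be a product of polarised $K3$ surfaces, and let $M^{(i)}$ be an irreducible moduli space of $\mu$-stable bundles on $S_i$, of positive dimension. For $E_i\in M^{(i)}$, the bundle $E=E_1\boxtimes E_2$ is stable and
\[
\Ext^1(E,E)=\Ext^1(E_1,E_1)\oplus\Ext^1(E_2,E_2).
\]
So $M^{(1)}\times M^{(2)}$ is an open subset of a component $M$. If $E_1$ bubbles at a point $x$, then $E$ bubbles along $\{x\}\times S_2$. Here $\Mbar$ has two independent reflexive $2$-forms. Hence, in Theorem~\ref{thm_main}, one cannot require $\Mbar$ to be an irreducible symplectic variety, even if $X$ is simply connected.
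\end{example}

\begin{example}[Powers of an abelian surface]
Let $A$ be a polarised abelian surface and let $X=A^n$. Take any homomorphisms $\ell_1,\dots,\ell_m\colon A^n\to A$ with integer coefficients, and any stable bundles $E_1,\dots,E_m$ on $A$. Then $\bigotimes_j\ell_j^*E_j$ is a direct sum of stable projectively hyperholomorphic bundles. Theorem~\ref{thm_main} and Corollary~\ref{cor_abelian} apply to every component through one of the summands, without any knowledge of its general member.
\end{example}

\begin{example}[Products of manifolds of $K3^{[n]}$-type]
Markman \cite{Mar24b} constructs projectively hyperholomorphic Fourier--Mukai kernels on products $Y\times Y'$ of manifolds of $K3^{[n]}$-type. Suppose that such a kernel is untwisted and that the K\"ahler class is integral. Tensor it with pull-backs of projectively hyperholomorphic bundles on $Y$ and $Y'$. Theorem~\ref{thm_main} applies to every component through a stable summand of the result.
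\end{example}

\appendix

\section{Proper neighbourhoods}

For Hausdorff spaces the following statement is classical. We need it for moduli spaces of simple sheaves as well.

\begin{lem}\label{lem_proper}
Let $Y\to D$ be a holomorphic map from a locally Hausdorff complex space. Let $C\subset Y_0$ be a compact open subset of the central fibre, any two points of which can be separated in $Y$. Then, after shrinking $D$, the set $C$ is the central fibre of a Hausdorff open subset of $Y$ which is proper over $D$.
\end{lem}
\begin{proof}
The diagonal of $Y$ is locally closed, so its complement in its closure is a closed subset of $Y\times Y$. By assumption this subset does not meet $C\times C$. By compactness, it does not meet $U\times U$ for some open neighbourhood $U$ of $C$, and then $U$ is Hausdorff.

Removing the closed set $Y_0\setminus C$, we may assume that $U\cap Y_0=C$. Choose an open neighbourhood $U'$ of $C$ with compact closure in $U$. Its boundary in $U$ is compact and disjoint from $Y_0$, so its image misses a disc around $0$. Over this disc, $U'$ is proper.
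\end{proof}

\section{Canonical degrees in a degeneration}

In a projective family, the next lemma would follow from the semicontinuity of the geometric genus of complete intersection curves. In our situation these curves exist only in the central fibre. We therefore work with their numerical types, in the sense of Artin and Winters \cite{AW71}.

\begin{lem}\label{lem_degree}
Let $\kM\to D$ be a proper map from a complex manifold, smooth with connected fibres of dimension $d\geq2$ over $D\setminus\{0\}$. Assume that $\kM_0=\sum_im_iM_i$ has simple normal crossings and projective components. Let $\psi\colon\kM_0\to\PP^m$ be a continuous map, algebraic on each $M_i$, and let $N$ be the pull-back of the hyperplane class. Suppose that
\begin{enumerate}
\item $\dim\psi(M_0)=d$, and $\dim\psi(M_i)<d$ for $i\neq0$;
\item $H^0(\kM_t,K_{\kM_t})\neq0$ for $t\neq0$;
\item $\sum_im_i\,(K_{\kM}\cdot N^{d-1}\cdot M_i)=0$.
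\end{enumerate}
Then $K_{M_0}\cdot N^{d-1}\leq0$.
\end{lem}
\begin{proof}
By (2) and Grauert's theorem, after shrinking $D$ the class $K_{\kM}$ is represented by an effective divisor. Let $Z$ be its horizontal part.

Let $\Gamma\subset\kM_0$ be the preimage of a general linear subspace of codimension $d-1$. By Bertini's theorem, each $\Gamma\cap M_i$ is a smooth curve, possibly empty, which is transverse to the double locus and avoids the triple locus. No component of $\Gamma$ lies in $Z$, and $\Gamma_0=\Gamma\cap M_0$ is irreducible.

For irreducible components $\Gamma_a\subset M_i$ and $\Gamma_b\neq\Gamma_a$ of $\Gamma$, put
\[
\mu_a=m_i,\qquad k_a=K_{\kM}\cdot\Gamma_a,\qquad e_{aa}=M_i\cdot\Gamma_a,\qquad e_{ab}=\#(\Gamma_a\cap\Gamma_b).
\]
For every $j$ we have $M_j\cdot\Gamma_a=\sum_{\Gamma_b\subset M_j}e_{ab}$. Since the divisor $\kM_0$ is principal, this gives
\begin{equation}\label{eq_fibre}
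\sum_b\mu_be_{ab}=0\quad\text{for all }a .
\end{equation}
By adjunction, $k_a+e_{aa}=K_{M_i}\cdot\Gamma_a$. For $a\neq0$, the curve $\Gamma_a$ is contracted by $\psi$ because of (1), so its normal bundle in $M_i$ is trivial. Therefore
\begin{equation}\label{eq_adj}
k_0+e_{00}\geq K_{M_0}\cdot N^{d-1},\qquad k_a+e_{aa}\geq-2\quad\text{for }a\neq0 ,
\end{equation}
and for the moment the first inequality is an equality.

Consider a connected component of $\Gamma$, and the cycle $\sum\mu_a\Gamma_a$ supported on it. By \eqref{eq_fibre} and the symmetry of $(e_{ab})$, every $M_j$ has degree zero on this cycle. So its canonical degree equals its intersection with $Z$, which is non-negative. By (3), these degrees add up to zero, and hence they all vanish. We keep only the indices in the connected component of $\Gamma_0$. Then
\begin{equation}\label{eq_sum}
\sum_a\mu_ak_a=0 .
\end{equation}

Suppose that $k_a<0$ for some $a\neq0$. By connectedness and \eqref{eq_fibre} we have $e_{aa}<0$, so \eqref{eq_adj} forces $k_a=e_{aa}=-1$. We contract this index numerically: we delete $a$, and make the replacements
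\[
e_{bc}\mapsto e_{bc}+e_{ab}e_{ac},\qquad k_b\mapsto k_b-e_{ab}.
\]
The new configuration is connected, and its off-diagonal entries are non-negative. Since $\mu_a=\sum_{b\neq a}\mu_be_{ab}$, the equations \eqref{eq_fibre} and \eqref{eq_sum} are preserved. The inequalities \eqref{eq_adj} are preserved too, because $k_b+e_{bb}$ increases by $e_{ab}(e_{ab}-1)\geq0$.

After finitely many contractions we have $k_a\geq0$ for all $a\neq0$. Then $k_0\leq0$ by \eqref{eq_sum}, and $e_{00}\leq0$ by \eqref{eq_fibre}. The first inequality in \eqref{eq_adj} now gives the result.
\end{proof}

\end{document}
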